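\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exmp}[theo]{Example}
\newtheorem{conv}[theo]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Htor}{H^{\mathrm{tor}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
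\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\title{Duality for zero-cycles on homogeneous spaces over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$ and let $X$ be a smooth projective compactification of $G/H$, where $H\subset G$ are connected linear algebraic groups over $K$. We prove that the Brauer--Manin pairing is a perfect duality between the Chow group of zero-cycles of degree zero on $X$ and the finite group $\Br(X)/\Br(K)$. We also show that every zero-cycle of degree one is rationally equivalent to a rational point. There is no restriction on $p$ or on the ramification of $G$ and $H$. The rational equivalences come from explicit cyclic covers of the line, on which torsors under a given torus take, along two fibers, all the values that reciprocity permits.
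\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a $p$-adic field $K$. We write $CH_0(X)$ for its Chow group of zero-cycles and $A_0(X)$ for the kernel of the degree map. Evaluation of Brauer classes at closed points gives the \emph{Brauer--Manin pairing}
\begin{equation}\label{BM}
A_0(X)\times \Br(X)/\Br(K)\rightarrow \Q/\Z .
\end{equation}
For a curve this pairing detects every zero-cycle (\cite{Lic}). In higher dimension even the size of $A_0(X)$ is hard to control. For rationally connected varieties the expectation is the following (\cite{CT95}, \cite{KS}).

\begin{conj}\label{conj}
If $X$ is geometrically rationally connected, then $A_0(X)$ is finite.
\end{conj}

For such a variety $\Br(X)/\Br(K)$ is finite. The conjecture therefore holds, in a sharp form, whenever \eqref{BM} has trivial left kernel. This is the case for geometrically rational surfaces (\cite{CT83}). On the other hand, Parimala and Suresh (\cite{PS}) found quadric fibrations over the line for which the left kernel is nonzero.

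In this paper we consider compactifications of homogeneous spaces of linear groups. For a compactification of a connected linear group, Colliot-Th\'el\`ene (\cite{CT05}) proved that $A_0(X)$ is the sum of a finite group and a $p$-primary group of finite exponent, and he pointed to wild ramification as the obstacle to controlling the second summand. The work of Saito and Sato (\cite{SS}, see also \cite{CT11}) gives the same conclusion for all rationally connected varieties. Merkurjev (\cite{Mer}) determined $A_0(X)$ for tori of dimension at most three. For $G/H$ with $H$ connected, Colliot-Th\'el\`ene and Kunyavski\u{\i} (\cite{CK}) constructed a surjection from the set of $R$-equivalence classes of $X(K)$ onto a finite group dual to $\Br(X)/\Br(K)$, and asked whether it is injective. Our main result answers the corresponding question for zero-cycles.

\begin{theo}\label{main}
Let $G$ be a connected linear algebraic group over a $p$-adic field $K$, let $H\subset G$ be a connected closed subgroup, and let $X$ be a smooth projective compactification of $Y=G/H$. Then \eqref{BM} is a perfect pairing of finite groups. Moreover, every zero-cycle of degree one on $X$ is rationally equivalent to a point of $Y(K)$.
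\end{theo}

In particular Conjecture \ref{conj} holds for $X$, and $A_0(X)$ can be computed. Homogeneous spaces without a rational point, and $R$-equivalence itself, are not treated here.

\begin{exmp}
Let $G$ be semisimple and simply connected. Then $A_0(X)$ is dual to $\Sha^1_\omega(K,\widehat H)$, the group of classes in $H^1(K,\widehat H)$ that vanish on all procyclic subgroups of the Galois group. Thus $A_0(X)=0$ if $H$ is semisimple, or more generally if the Galois group acts on the characters of $H$ through a cyclic quotient.
\end{exmp}

\subsection{Torsors on curves}
The main difficulty is to replace a point defined over an extension of $K$ by rational points. We do this by means of the next theorem, which concerns only curves and tori.

\begin{theo}\label{curves}
Let $\ell$ be a prime number, possibly equal to $p$. Assume that $\mu_\ell\subset K$ and that the residue field of $K$ has more than $\ell+1$ elements. Let $T$ be a $K$-torus, let $a\in K^\times$, and put $K_a=K[y]/(y^\ell-a)$. There exist a smooth projective geometrically connected curve $C$ over $K$ and a function $w$ on $C$ with
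\[\dv(w)=\Sigma_0-\Sigma_\infty,\qquad \Sigma_0\simeq\Spec K_a,\qquad \Sigma_\infty\simeq\Spec K^\ell,\]
having the following property. If $\alpha\in H^1(\Sigma_0,T)$ and $\beta\in H^1(\Sigma_\infty,T)$ have the same corestriction in $H^1(K,T)$, then some $T$-torsor on $C$ restricts to $\alpha$ and $\beta$.
\end{theo}

\subsection{A consequence for number fields}
Combining Theorem \ref{main} with Borovoi's theorem on weak approximation, we obtain the following.

\begin{cor}\label{global}
Let $H\subset G$ be connected linear algebraic groups over a number field $k$, and let $X$ be a smooth projective compactification of $Y=G/H$. For every zero-cycle $z$ of degree one on $X$ there is a point of $Y(k)$ which is rationally equivalent to $z$ over $k_v$ for all finite places $v$.
\end{cor}

\subsection{Outline of the proof}
After a standard reduction, the class of a point $y\in Y(L)$ depends only on the associated $H$-torsor. This gives maps $\phi_L:H^1(L,H)\to A_0(X_L)$, one for each finite extension $L/K$, whose sources are finite abelian groups.

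\subsection*{Additivity and norms}
We first show that the $\phi_L$ are homomorphisms which commute with norms. The relevant classes are lifted to a suitable maximal torus of $H$ and interpolated by Theorem \ref{curves}. The resulting torsor need not come from a map $C\to X$. We deal with this by using the higher form of Serre's Conjecture II studied by Izquierdo and Lucchini Arteche (\cite{ILA}). It follows that $\phi_K$ is surjective. We then find its kernel, by writing classes as norms from fields over which they move in families parametrized by $\G_m$.

\subsection*{Wild ramification}
By local duality for $1$-motives, Theorem \ref{curves} reduces to showing that over a splitting field $E$ of $T$ the points of $\Sigma_0\cup\Sigma_\infty$ satisfy no relation modulo $[E:K]$ except the one given by $w$. We prove this by counting zeros of functions in discs. When $\ell=p$, the discs are separated by a region on which the cover is wildly ramified, and we need all closed points of that region to have degree divisible by $p$ over $E$. This comes from the filtration of the units of the maximal tame extension of $K$.

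\subsection*{Notation}
Cohomology is \'etale or Galois cohomology, and $\Gamma_L$ is the absolute Galois group of a field $L$. The valuation $v$ of $\Kb$ is normalized by $v(K^\times)=\Z$. For a torus $T$ we write $\widehat T$ and $T_*$ for the lattices of geometric characters and cocharacters. Push-forward of cycles along a finite extension is denoted by $N_{L/K}$.

\section{Galois cohomology and zero-cycles}

In this section we construct the maps $\phi_L$, and we show that a torsor on a curve gives relations among their values.

\subsection{Reductions}\label{reductions}
A connected reductive group is \emph{quasi-trivial} if it is an extension of a quasi-trivial torus by a semisimple simply connected group. Choose Levi subgroups $H_1\subset H$ and $G_1\subset G$ with $H_1\subset G_1$. Then $G/H_1$ is the product of $G_1/H_1$ with an affine space. The generic fiber of $G/H_1\to G/H$ is a torsor under a unipotent group, hence also an affine space. By stable birational invariance, $G_1/H_1\to G/H$ induces isomorphisms on the groups $CH_0$ and $\Br$ of smooth compactifications. Next, $G_1$ is the quotient of a quasi-trivial group by a central torus (\cite[\S3]{CT08}), and the inverse image of $H_1$ in this group is connected and reductive. We may therefore adopt the following convention.

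\begin{conv}\label{convention}
From now on $G$ is reductive and quasi-trivial, and $H$ is connected and reductive. We write $o\in Y(K)$ for the base point and $\Htor$ for the largest quotient torus of $H$.
\end{conv}

Under this convention one has, over any field of characteristic zero,
\begin{equation}\label{brauer}
\Br(X)/\Br(K)\simeq\Sha^1_\omega(K,\widehat H)
\end{equation}
by \cite{CK} and \cite{BDH}. For every finite extension $L$ of the $p$-adic field $K$ we have $H^1(L,G)=1$, by Kneser's theorem, and $R$-equivalence on $G(L)$ is trivial (\cite{BK}, \cite[\S\S8--9]{CT08}).

\subsection{Abelian cohomology}
Let $H^{\mathrm{sc}}$ be the simply connected cover of the derived group of $H$, and let $\mu$ be the kernel of $H^{\mathrm{sc}}\to H$. For a maximal torus $T\subset H$, let $T^{\mathrm{sc}}$ be its inverse image in $H^{\mathrm{sc}}$. We use the following results of Kottwitz and Borovoi (\cite{Kot}, \cite{Bor98}). For $L/K$ finite there is a bijection
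\[H^1(L,H)\simeq\mathbb{H}^1(L,[T^{\mathrm{sc}}\to T]),\]
compatible with restriction, and the right-hand side is canonically independent of $T$. So the sets $H^1(L,H)$ are abelian groups, with restriction and corestriction maps satisfying the double coset formula. There are exact sequences, compatible with these maps,
\begin{gather}
H^1(L,T)\to H^1(L,H)\to H^2(L,T^{\mathrm{sc}}),\label{seqT}\\
H^2(L,\mu)\to H^1(L,H)\to H^1(L,\Htor)\to 0.\label{seqmu}
\end{gather}
We call $T$ \emph{elliptic over $L$} if $T^{\mathrm{sc}}_L$ is anisotropic. In that case $H^2(L,T^{\mathrm{sc}})=0$ by local duality, so $H^1(L,T)\to H^1(L,H)$ is surjective.

\begin{lem}\label{elliptic}
Let $L=K$, or let $L/K$ be cyclic of prime degree. Then $H$ has a maximal torus, defined over $K$, which is elliptic over $L$. If $H$ is split and $L=K$, this torus can be chosen to split over an unramified extension.
\end{lem}

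\begin{proof}
The group $H^{\mathrm{sc}}$ is a product of Weil restrictions of absolutely almost simple groups. Working over their fields of definition, we may assume that $H$ is simply connected and absolutely almost simple. Let $R$ be its root system, $V$ the span of $R$, $r=\dim V$, and $W$ the Weyl group. Let $\theta:\Gamma_K\to\Aut(R)/W$ be the action on the Dynkin diagram. Every continuous lift $\rho:\Gamma_K\to\Aut(R)$ of $\theta$ is realized by a maximal torus of the quasi-split inner form of $H$ (\cite{Gil04}, \cite{Rag}). An anisotropic maximal torus embeds in all inner forms (\cite[\S10]{Kot}). So it suffices to find $\rho$ such that $\Gamma_L$ fixes no nonzero vector of $V$. Choose a quadratic character $\chi$ of $\Gamma_K$ which is nontrivial on $\Gamma_L$.

\emph{Case 1: $\theta$ is trivial.} The group $W$ has a reflection subgroup of rank $r$ all of whose factors are of type $A$. One can take $A_1^r$ if $-1\in W$, $A_3\times A_1^{r-3}$ in $D_r$ with $r$ odd, and $A_2^3$ in $E_6$. On a factor $A_{n-1}$, let $\Gamma_K$ act by permuting the embeddings of an extension of $K$ of degree $n$. We take this extension totally ramified if $L/K$ is nontrivial and unramified, and unramified otherwise. Then $\Gamma_L$ permutes the embeddings transitively, as required. This also proves the last assertion.

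\emph{Case 2: $\theta$ is given by a nontrivial quadratic character $\varepsilon$.} If $-1\notin W$, take $\rho=\varepsilon\rho_0$, where $\rho_0=1$ if $\varepsilon|_{\Gamma_L}\neq1$ and $\rho_0$ is given by Case 1 otherwise. If $-1\in W$, then $R=D_r$ with $r$ even, and any action by signed permutations whose product of signs is $\varepsilon$ lifts $\theta$. If $\varepsilon|_{\Gamma_L}\neq 1$, take $V=V_3\oplus\varepsilon^{\oplus(r-3)}$, with $V_3$ given by Case 1 for $D_3=A_3$. Otherwise take $V=\chi^{\oplus(r-1)}\oplus\chi\varepsilon$.

\emph{Case 3: the image of $\theta$ has order $3$ or $6$.} Then $R=D_4$ and $-1\in W$. Let $\theta$ act by diagram automorphisms, so that $V=1\oplus1\oplus V_2$ with $V_2$ the standard representation of $S_3$. Take $\rho=\chi\theta$. The group $\theta(\Gamma_L)$ is normal in $\theta(\Gamma_K)$, so it is trivial or contains an element of order $3$. In both cases $\Gamma_L$ has no nonzero fixed vector.
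\end{proof}

\subsection{Relation to zero-cycles}
Let $L/K$ be finite. Sending $y\in Y(L)$ to the fiber of $G\to Y$ above it defines a map $Y(L)\to H^1(L,H)$. It is surjective because $H^1(L,G)=1$, and its fibers are the orbits of $G(L)$. Since $R$-equivalence on $G(L)$ is trivial, two points of the same orbit are rationally equivalent on $X_L$.

\begin{defn}
For $\alpha\in H^1(L,H)$, choose $y\in Y(L)$ with class $\alpha$ and put
\[\phi_L(\alpha)=[y]-[o]\in A_0(X_L).\]
\end{defn}

The maps $\phi_L$ commute with restriction. By the moving lemma, $A_0(X)$ is generated by the classes $N_{L/K}\phi_L(\alpha)$, as $L$ and $\alpha$ vary. To produce relations among them we need the following consequence of known cases of Serre's Conjecture II.

\begin{prop}\label{serre}
Let $F$ be a field containing $K$ and let $Z$ be a $G$-torsor over $F$.
\begin{enumerate}
\item If $\operatorname{cd}F\leq2$, then $Z$ has a zero-cycle of degree one.
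\item If $\operatorname{cd}F\leq3$, then $F^\times$ is generated by norms from finite extensions $F'/F$ with $Z(F')\neq\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Quasi-trivial tori have trivial $H^1$, so we may assume that $G$ is semisimple and simply connected. For groups without factors of type $E_6$ or $E_7$, assertion (1) is part of the unconditional result of \cite{ILA}. Over a field of characteristic zero and cohomological dimension at most $2$, a simply connected group of type $E_6$, respectively $E_7$, has trivial $H^1$ if its Tits algebra has index at most $3$, respectively $4$ (\cite{Gil01}; see also \cite[Chapter 8]{Gil19}). Our group is defined over a $p$-adic field, where index equals exponent. So these indices are at most $3$ and $2$, and (1) follows.

For (2) we use the transfer principle for norm groups of \cite{ILA}. In our situation it says that (2) holds if $Z$ descends to a countable subfield $F_0\subset F$ and acquires a zero-cycle of degree one over every extension of $F_0$ of cohomological dimension at most $2$. Choose $F_0$ such that $G$ and $Z$ are defined over $F_0$ and the above bounds on the indices hold over $F_0$. The proof of (1) then applies to these extensions.
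\end{proof}

If $\xi$ is an $H$-torsor over a $K$-scheme $U$, we write $Z_\xi\to U$ for the $G$-torsor of $H$-equivariant maps $\xi\to G_U$. The image of such a map is a coset of $H$. We thus get a morphism $q:Z_\xi\to Y$ which sends a point above $z\in U$ to a point whose class is the fiber $\xi_z$.

\begin{lem}\label{lifting}
Let $L/K$ be finite, let $C$ be a smooth projective connected curve over $L$, and let $\xi$ be an $H$-torsor on a dense open subset $U\subset C$. Assume that $U=C$, or that the generic fiber of $Z_\xi$ has a zero-cycle of degree one. Then for every $f\in L(C)^\times$ whose divisor is supported in $U$,
\[\sum_{z\in U}\ord_z(f)\,N_{L(z)/L}\,\phi_{L(z)}(\xi_z)=0\quad\text{in }A_0(X_L).\]
\end{lem}

\begin{proof}
We can write $f=\prod_i N_{F_i/L(C)}(f_i)$, where each $F_i$ is the function field of a smooth projective curve $C_i$ finite over $C$, the torsor $Z_\xi$ is trivial over $F_i$, and $\dv(f_i)$ lies above $U$. If $U=C$ this follows from Proposition \ref{serre}(2), because $L(C)$ has cohomological dimension $3$. In the other case we take for the $f_i$ suitable powers of $f$.

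A generically trivial $G$-torsor over a regular semilocal domain containing $K$ is trivial (\cite{FP}). Hence $Z_\xi$ has a rational section $s_i$ over $C_i$ which is defined along the support of $\dv(f_i)$. The map $q\circ s_i$ extends to a morphism $C_i\to X_L$. Pushing $\dv(f_i)$ forward, and using that it has degree zero, we get
\[\sum_{z'\in C_i}\ord_{z'}(f_i)\,[L(z'):L(z)]\,N_{L(z)/L}\,\phi_{L(z)}(\xi_z)=0,\]
where $z$ is the image of $z'$ in $C$. Summing over $i$ gives the lemma.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The curves}\label{thecurves}
In this subsection and the next we work under the hypotheses of Theorem \ref{curves}. Let $\zeta\in K$ be a primitive $\ell$th root of unity and put $\tau=\ell\, v(\zeta-1)$. Thus $\tau=0$ if $\ell\neq p$, and $\tau=p\,v(p)/(p-1)$ if $\ell=p$. In both cases
\begin{equation}\label{binom}
v\left(\binom{1/\ell}{n}\right)\geq -n\tau\qquad(n\geq0),
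\end{equation}
so the binomial series $(1+s)^{1/\ell}$ converges for $v(s)>\tau$.

We may multiply $a$ by an $\ell$th power. By the assumption on the residue field, we are then in one of the following two cases, in each of which we define $b\in K$ and choose $c\in K^\times$.
\begin{enumerate}
\item[(I)] The integer $v(a)$ is prime to $\ell$. We put $b=0$ and choose $c\in a^{-1}K^{\times\ell}$.
\item[(II)] Both $a$ and $1-a$ are units. We put $b=a$ and choose $c$ with $v(c)$ prime to $\ell$.
\end{enumerate}
In both cases $v(c)$ is prime to $\ell$, and we arrange that $v(c)>\tau$. For a positive multiple $N$ of $\ell$, let $C$ be the smooth projective curve defined by
\begin{equation}\label{eq0}
y^\ell=a\,\frac{1+x}{1+bx},\qquad x=cw^N .
\end{equation}
It is geometrically connected, since the right-hand side has simple zeros as a function of $w$. The equation can also be written as
\begin{equation}\label{eqinf}
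(y/h)^\ell=\frac{1+x^{-1}}{1+b'x^{-1}},
\end{equation}
where $h=(ac)^{1/\ell}w^{N/\ell}\in K[w]$ and $b'=0$ in case (I), while $h=1$ and $b'=a^{-1}$ in case (II). Note that $b$ and $b'$ are integral, and that $1-b$ and $1-b'$ are units. The two equations show that $w:C\to\mathbb{P}^1$ is \'etale over $0$ and $\infty$, with fibers $\Sigma_0\simeq\Spec K_a$ and $\Sigma_\infty\simeq\Spec K^\ell$. Put $\Sigma=\Sigma_0\sqcup\Sigma_\infty$.

Fix a finite Galois extension $E/K$ which splits $T$ and $K_a$; it does not depend on $N$. Put $\mathfrak g=\Gal(E/K)$ and $M=[E:K]$. Let $D$ be the free abelian group on $\Sigma(E)$, and let $\overline D=D/\Z\dv(w)$. The group $\overline D$ is torsion free.

\begin{prop}\label{theta}
If $N$ is sufficiently divisible, there is a $\mathfrak g$-equivariant homomorphism
\[\Theta:\Pic(C_E)\to\overline D/M\overline D\]
which sends the class of each $P\in\Sigma(E)$ to $P$.
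\end{prop}

\begin{proof}
Put $\rho=(\tau-v(c))/N$ and $\rho'=(\tau+v(c))/N$. The numerators are nonzero, so we may take $N$ such that the orders of $\rho$ and $\rho'$ in $\Q/v(E^\times)$ are divisible by $\ell M$.

\medskip
\emph{Step 1: a partition of the curve.} We call a point of $C(\Kb)$ \emph{inner} if $v(x)>\tau$, \emph{outer} if $v(x)<-\tau$, \emph{middle} if $-\tau<v(x)<\tau$, and a \emph{boundary} point if $v(x)=\pm\tau$. We use the same words for closed points of $C_E$. Middle points occur only when $\ell=p$. At a boundary point $v(w)$ equals $\rho$ or $-\rho'$. Hence boundary points have degree divisible by $\ell M$ over $E$.

Write $(1+x)/(1+bx)=1+s$, so that $s=(1-b)x/(1+bx)$. At an inner point $v(s)>\tau$, and so
\[y=y(P)\,(1+s)^{1/\ell}\]
for a unique $P\in\Sigma_0(E)$. This splits the inner points into sets $U_P$, each mapped bijectively by $w$ onto the disc $v(w)>\rho$. In the same way, \eqref{eqinf} splits the outer points into sets $U_P$ with $P\in\Sigma_\infty(E)$. We have $\sigma U_P=U_{\sigma P}$ for all $\sigma\in\Gamma_K$.

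\medskip
\emph{Step 2: zeros in the discs.} For $f\in E(C)^\times$, let $d_P(f)$ be the degree of the part of $\dv(f)$ lying in $U_P$. We claim that $d_P(f)$ modulo $\ell M$ is the same for all $P\in\Sigma_0(E)$.

Let $\mathcal R$ be the ring of series $g=\sum r_nw^n\in E[[w]]$ for which the numbers $v(r_n)+n\rho$ are bounded below. These numbers lie in a discrete set, so for $g\neq0$ they have a minimum $\omega(g)$, and $\omega$ is a valuation on $\mathcal R$. By the Weierstrass preparation theorem, the least $n$ at which the minimum is attained is the number of zeros of $g$ in the disc $v(w)>\rho$. We have $s\in\mathcal R$ and $\omega(s)=\tau$, so $(1+s)^{1/\ell}\in\mathcal R$ by \eqref{binom}. Taylor expansion at $P$ therefore embeds $E[w,y]$ in $\mathcal R$, and gives a valuation $\omega_P$ of $E(C)$ with
\begin{equation}\label{congr}
\omega_P(f)\equiv d_P(f)\,\rho\pmod{v(E^\times)} .
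\end{equation}

All the $\omega_P$ extend the same valuation $\omega$ of $E(w)$. We check that this extension is unique. The residue field of $\omega$ is a rational function field $\kappa(t)$ over the residue field $\kappa$ of $E$, where $t$ is the residue of a monomial in $w$ of positive degree. The residue of $x/(\zeta-1)^\ell$ is a nonconstant monomial in $t$. If $\ell\neq p$, the residue of $1+s$ has the form $(1+\gamma t^j)/(1+\bar b\gamma t^j)$ with $\gamma\neq0$, $j\geq1$ and $\bar b\neq1$. Its zeros have multiplicity prime to $\ell$, so it is not an $\ell$th power. If $\ell=p$, write $y=y(P)(1+(\zeta-1)\eta)$. Then $\eta$ satisfies a monic equation with integral coefficients, whose reduction has the form
\[\bar\eta^{\,p}-\bar\eta=\gamma t^j,\qquad \gamma\neq0,\quad j\geq1 .\]
A solution in $\kappa(t)$ would be a nonconstant polynomial, and then the left-hand side would have at least two nonconstant terms. So there is no solution. In both cases any extension of $\omega$ to $E(C)$ has residue degree $\ell$, and hence is unique.

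Thus $\omega_P$ does not depend on $P$, and the claim follows from \eqref{congr}. The same argument, applied to \eqref{eqinf} with $w^{-1}$ and $\rho'$ in place of $w$ and $\rho$, shows that $d_P(f)$ modulo $\ell M$ is the same for all $P\in\Sigma_\infty(E)$.

\medskip
\emph{Step 3: the middle points.} Let $\ell=p$. We claim that, for $N$ sufficiently divisible, every middle point has degree divisible by $p$ over $E$.

Let $K^t$ be the maximal tamely ramified extension of $K$; its value group is $\Z_{(p)}$. Then $E^t=EK^t$ is the maximal tamely ramified extension of $E$. The group $\Gal(E^t/K^t)$ is the wild inertia group of $E/K$. Let $m$ be its order and let $\pi_E$ be a uniformizer of $E$. We make two observations, neither of which involves $N$.

First, the powers $\pi_E^i$ with $0\leq i<m$ form a basis of $E^t/K^t$, and their valuations are distinct modulo $\Z_{(p)}$. For $\sigma\in\Gal(E^t/K^t)$ we have $v(\sigma\pi_E/\pi_E-1)\geq v(\pi_E)$. Expanding in this basis, we get $v(\sigma e/e-1)\geq v(\pi_E)$ for every $e\in E^{t\times}$. Consequently
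\begin{equation}\label{normpower}
v\bigl(N_{E^t/K^t}(e)/e^m-1\bigr)\geq v(\pi_E).
\end{equation}

Second, call $g\in K^{t\times}$ \emph{reduced} if $0<v(g-1)<\tau$ and $v(g-1)\notin p\Z_{(p)}$. A $p$th power is never reduced, because $0<v(e^p-1)<\tau$ implies $v(e^p-1)=p\,v(e-1)$. If $g$ and $g'$ are reduced and $v(g-1)\neq v(g'-1)$, then $g/g'$ is reduced. So for reduced $g$ the number $v(g-1)$ depends only on the class of $g$ modulo $p$th powers. By Kummer theory, only finitely many such classes become trivial in $E^t$. Hence the set
\[\mathcal S=\{v(g-1): g\in K^{t\times}\text{ is reduced and is a $p$th power in }E^t\}\subset(0,\tau)\]
is finite.

Now suppose that $z$ is a middle point of degree prime to $p$ over $E$. Then $z$ is defined over $E^t$. Let $w$ and $x$ denote their values at $z$; they lie in $E^{t\times}$. We have
\begin{equation}\label{vx}
v(x)-v(c)=Nv(w)\in \tfrac{N}{m}\,\Z_{(p)} .
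\end{equation}
If $pm$ divides $N$, it follows that $v(x)\notin p\Z_{(p)}$, and in particular $v(x)\neq0$. Put $(u,b_1)=(x,b)$ if $v(x)>0$, and $(u,b_1)=(x^{-1},b')$ if $v(x)<0$. Since $a\in E^{\times p}$, equations \eqref{eq0} and \eqref{eqinf} show that $(1+u)/(1+b_1u)$ is a $p$th power in $E^t$.

Put $x_0=c\,N_{E^t/K^t}(w)^{N/m}\in K^t$. By \eqref{normpower} we have $v(x_0/x-1)>\tau$ as soon as $N$ is divisible by a large power of $p$, which does not depend on $z$. Let $u_0$ be obtained from $x_0$ as $u$ was from $x$, and put
\[g=\frac{1+u_0}{1+b_1u_0}\in K^{t\times}.\]
The quotient of $g$ by $(1+u)/(1+b_1u)$ has the form $1+\delta$ with $v(\delta)>\tau$. So $g$ is a $p$th power in $E^t$. As $1-b_1$ is a unit, $v(g-1)=|v(x)|$, and $g$ is reduced. Therefore $|v(x)|\in\mathcal S$. The finitely many rational numbers $\pm s-v(c)$ with $s\in\mathcal S$ are nonzero, because $v(c)>\tau$. For $N$ sufficiently divisible none of them lies in $\frac Nm\Z_{(p)}$. This contradicts \eqref{vx}, and the claim is proved.

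\medskip
\emph{Step 4: the homomorphism.} Let $\Delta\in\overline D$ be the common class of $\sum_{P\in\Sigma_0(E)}P$ and $\sum_{P\in\Sigma_\infty(E)}P$. For a closed point $z$ of $C_E$, define
\[\Theta(z)=\begin{cases}
\deg(z)\cdot P,&\text{if $z$ lies in }U_P,\\
(\deg(z)/\ell)\cdot\Delta,&\text{if $z$ is a middle point},\\
0,&\text{if $z$ is a boundary point.}
\end{cases}\]
By Step 3 this is a well-defined map from divisors to $\overline D/M\overline D$. It is $\mathfrak g$-equivariant and sends each $P\in\Sigma(E)$ to $P$.

Let $f\in E(C)^\times$. By Step 2 there are integers $d_0$ and $d_\infty$ such that $d_P(f)$ is congruent modulo $\ell M$ to $d_0$ for $P\in\Sigma_0(E)$, and to $d_\infty$ for $P\in\Sigma_\infty(E)$. Let $\ell d$ be the degree of the middle part of $\dv(f)$. Since $\dv(f)$ has degree zero, and its boundary part has degree divisible by $\ell M$, we have $\ell(d_0+d_\infty+d)\equiv0\pmod{\ell M}$. Hence
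\[\Theta(\dv f)=(d_0+d_\infty+d)\,\Delta=0 .\qedhere\]
\end{proof}

\subsection{Torsors with prescribed fibers}

\begin{proof}[Proof of Theorem \ref{curves}]
Take $C$ as in Proposition \ref{theta}. Let $J$ be its Jacobian and $J_\Sigma$ its generalized Jacobian with modulus $\Sigma$. Let $\mathcal K$ be the kernel of the surjection of \'etale sheaves $T_C\to i_*T_\Sigma$, where $i$ is the inclusion of $\Sigma$. We have an exact sequence
\[H^1(C,T)\to H^1(\Sigma,T)\to H^2(C,\mathcal K).\]
The only nonzero cohomology group of $\mathcal K$ on $C_{\Kb}$ is $H^1=T_*\otimes\Pic(C_{\Kb},\Sigma_{\Kb})$. Thus $H^2(C,\mathcal K)$ is the first Galois cohomology group of this module. Up to sign, the second map above factors through the map
\[H^1(\Sigma,T)=H^1(K,T_*\otimes R_{\Sigma/K}\G_m)\to H^1(K,T_*\otimes J_\Sigma)\]
induced by $R_{\Sigma/K}\G_m\to J_\Sigma$. It suffices to show that this map kills $(\alpha,\beta)$.

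Let $D^0\subset D$ be the subgroup of divisors of degree zero. The Cartier dual of $J_\Sigma$ is the $1$-motive $[D^0\to J]$ given by the divisor class map, and the dual of $R_{\Sigma/K}\G_m\to J_\Sigma$ is induced by the inclusion $D^0\subset D$. By the local duality theorem of Harari and Szamuely (\cite[Theorem 0.1]{HS}), an element of $H^1(K,T_*\otimes J_\Sigma)$ vanishes if it is orthogonal to $\mathbb H^0(K,[\widehat T\otimes D^0\to\widehat T\otimes J])$. By functoriality of the pairing, it is therefore enough to show that $(\alpha,\beta)$ is orthogonal to the image in $H^1(K,\widehat T\otimes D)$ of every
\[\gamma\in\ker\bigl(H^1(K,\widehat T\otimes D^0)\to H^1(K,\widehat T\otimes J)\bigr).\]

The group $\Gamma_E$ acts trivially on the lattice $\widehat T\otimes D^0$, so $\gamma$ lies in $H^1(\mathfrak g,\widehat T\otimes D^0)$. Inflation is injective on $H^1$, so $\gamma$ dies in $H^1(\mathfrak g,\widehat T\otimes J(E))$. Here $J(E)=\Pic^0(C_E)$, as $C(E)\neq\emptyset$. Applying $\Theta$, we see that $\gamma$ dies in $H^1(\mathfrak g,\widehat T\otimes\overline D/M\overline D)$. Since $\overline D$ is torsion free, the image of $\gamma$ in $H^1(\mathfrak g,\widehat T\otimes\overline D)$ is divisible by $M=|\mathfrak g|$, and hence is zero. It follows that the image of $\gamma$ in
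\[H^1(K,\widehat T\otimes D)=H^1(\Sigma_0,\widehat T)\oplus H^1(\Sigma_\infty,\widehat T)\]
comes from $\widehat T\otimes\dv(w)$. That is, it equals $(\res\gamma_0,-\res\gamma_0)$ for some $\gamma_0\in H^1(K,\widehat T)$. By the projection formula its pairing with $(\alpha,\beta)$ is $\langle\cores\alpha-\cores\beta,\gamma_0\rangle=0$.
\end{proof}

\subsection{Additivity and norms}
We return to an arbitrary $p$-adic field $K$ and to the setting of Convention \ref{convention}.

\begin{prop}\label{mackey}
The map $\phi_K$ is a homomorphism, and for every finite extension $L/K$ we have $N_{L/K}\circ\phi_L=\phi_K\circ\cores_{L/K}$. In particular, $\phi_K:H^1(K,H)\to A_0(X)$ is surjective.
\end{prop}

\begin{proof}
Suppose first that $K$ and a prime $\ell$ satisfy the hypotheses of Theorem \ref{curves}. Let $a\in K^\times$ and $\alpha\in H^1(K_a,H)$. The algebra $K_a$ is either $K^\ell$ or a cyclic field extension of degree $\ell$. By Lemma \ref{elliptic} and \eqref{seqT}, there is a maximal $K$-torus $T\subset H$ such that $\alpha$ lifts to some $\tilde\alpha\in H^1(K_a,T)$. Apply Theorem \ref{curves} to $\tilde\alpha$ and $(\cores\tilde\alpha,0,\dots,0)$. Then apply Lemma \ref{lifting} to the induced $H$-torsor on $C$ and to the function $w$. If $K_a$ is a field, we obtain
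\begin{equation}\label{cyclic}
N_{K_a/K}\,\phi_{K_a}(\alpha)=\phi_K(\cores\alpha).
\end{equation}
If $a=1$ and $\alpha=(\alpha_1,\alpha_2,0,\dots,0)$, we obtain $\phi_K(\alpha_1)+\phi_K(\alpha_2)=\phi_K(\alpha_1+\alpha_2)$.

Now let $K$ be arbitrary. Its unramified extensions of degrees $2$ and $3$ satisfy the hypotheses for $\ell=2$. So $\phi_K(\alpha_1)+\phi_K(\alpha_2)-\phi_K(\alpha_1+\alpha_2)$ is killed by $2$ and by $3$, and $\phi_K$ is a homomorphism.

Next let $\alpha\in H^1(L,H)$ and put $\delta=N_{L/K}\phi_L(\alpha)-\phi_K(\cores\alpha)$. Fix a prime $\ell$. Choose a finite Galois extension $\widetilde L/K$ containing $L$, $\mu_\ell$, and an unramified extension of degree prime to $\ell$ whose residue field has more than $\ell+1$ elements. Let $K'$ be the fixed field of an $\ell$-Sylow subgroup of $\Gal(\widetilde L/K)$. All finite extensions of $K'$ satisfy the hypotheses of Theorem \ref{curves} for $\ell$. Each factor of $L\otimes_KK'$ is reached from $K'$ by a tower of cyclic extensions of degree $\ell$, and \eqref{cyclic} applies to every step. By the double coset formula and the additivity of $\phi_{K'}$, we get $\res_{K'/K}\delta=0$. So $\delta$ is killed by $[K':K]$, which is prime to $\ell$. As $\ell$ is arbitrary, $\delta=0$.

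The last assertion follows, since the classes $N_{L/K}\phi_L(\alpha)$ generate $A_0(X)$.
\end{proof}

The proposition applies equally over every finite extension of $K$.

\subsection{Kummer classes}
Let $L/K$ be finite and let $\nu$ be a homomorphism from $\mu_n$ to an algebraic group over $L$. For $u\in L^\times$ we write $\nu_*(u)$ for the image under $\nu$ of the class of $u$ in $H^1(L,\mu_n)$, and we call it a \emph{Kummer class}. If $T$ is a torus and $\lambda\in H^1(L,T_*)$, then the cup product $\lambda\cup u\in H^1(L,T)$ is a Kummer class. Indeed, if $n\lambda=0$, then $\lambda$ is the boundary of some $\nu\in(T_*/n)^{\Gamma_L}=\Hom_L(\mu_n,T)$, and $\lambda\cup u=\pm\nu_*(u)$.

We use two infinite extensions of $L$: the maximal unramified extension, and the totally ramified extension generated by a compatible system of roots of all orders of a uniformizer. We refer to them as \emph{the two towers}. Their degrees are divisible by every integer, so both have cohomological dimension at most $1$ (\cite[Chapter II]{Ser}). If $L_1$ and $L_2$ are finite subextensions of the first and second tower, then
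\begin{equation}\label{towers}
L^\times=N_{L_1/L}(L_1^\times)\cdot N_{L_2/L}(L_2^\times),
\end{equation}
because the first factor contains the units and the second contains a uniformizer.

\begin{lem}\label{kummer}
The map $\phi_L$ vanishes on the Kummer classes in $H^1(L,H)$.
\end{lem}

\begin{proof}
Let $\nu:\mu_n\to H_L$ be a homomorphism. Its image is geometrically generated by one semisimple element, so it lies in the center of its connected centralizer. Hence $\nu$ factors through a maximal torus of $H_L$. It follows that $\nu_*$ is a homomorphism which takes norms to corestrictions.

Let $\xi$ be the $H$-torsor on $\G_{m,L}$ induced through $\nu$ by the $n$th power map. Its fiber at $u$ is $\nu_*(u)$. Let $L_\infty$ be one of the two towers. The field $L_\infty(t)$ has cohomological dimension at most $2$. By Proposition \ref{serre}(1), there is a finite subextension $L'$ of $L_\infty$ such that $Z_\xi$ has a zero-cycle of degree one over $L'(t)$. Lemma \ref{lifting}, applied to $f=(t-u')/(t-1)$, gives $\phi_{L'}(\nu_*(u'))=0$ for all $u'\in L'^\times$. By Proposition \ref{mackey}, the homomorphism $\phi_L\circ\nu_*$ kills $N_{L'/L}(L'^\times)$. We conclude by \eqref{towers}.
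\end{proof}

\begin{lem}\label{alcove}
Every Kummer class in $H^1(L,\Htor)$ is the image of a class in $H^1(L,H)$ which is killed by $\phi_L$.
\end{lem}

\begin{proof}
Let $\nu:\mu_n\to\Htor_L$ be a homomorphism. We first construct a canonical conjugacy class of lifts of $\nu$. Let $\Lambda$ be the cocharacter lattice of a maximal torus of $H_{\Kb}$, with Weyl group $W$ and coroot lattice $Q^\vee$. Write $\Lambda\otimes\Q=V\oplus V'$, where $V$ is spanned by the coroots and $V'$ is fixed by $W$. The projection of $\Lambda$ to $V$ lies in the coweight lattice, and its projection $\Lambda'$ to $V'$ is the cocharacter lattice of $\Htor$. We regard $\nu$ as a coset of $\Lambda'$ in $V'$.

Let $\mathcal B\subset V$ be the set of barycenters of the alcoves of the affine Weyl group $Q^\vee\rtimes W$. It is a single orbit of this group, and it is stable under translation by coweights. Hence $\mathcal B\times\nu\subset V\oplus V'$ is a single orbit of $\Lambda\rtimes W$. Its image in $\Lambda\otimes\Q/\Z$ defines, for a suitable $m$, a single conjugacy class of homomorphisms $\tilde\nu:\mu_{mn}\to H_{\Kb}$. Each of them lifts the composite
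\[\mu_{mn}\xrightarrow{\;m\;}\mu_n\xrightarrow{\;\nu\;}\Htor .\]
This class does not depend on the choice of the maximal torus, so it is stable under $\Gamma_L$. It is therefore the set of geometric points of a homogeneous space of $H_L$.

By Springer's theorem (\cite[III.2.4]{Ser}), a homogeneous space has a point over any perfect field of cohomological dimension at most $1$. So each of the two towers has a finite subextension $L'$ over which some $\tilde\nu$ is defined. For $u'\in L'^\times$, the class $\cores_{L'/L}\tilde\nu_*(u')$ maps to $\nu_*(N_{L'/L}u')$. It is killed by $\phi_L$, by Lemma \ref{kummer} and Proposition \ref{mackey}. The lemma now follows from \eqref{towers}.
\end{proof}

\subsection{The duality}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[\S1]{CS} there is an exact sequence of $K$-tori
\[1\to\Htor\to S\to P\to1\]
with $S$ flasque and $P=\prod_iR_{L_i/K}\G_m$. By \eqref{seqmu} and the vanishing of $H^1(K,P)$, the homomorphism $\psi:H^1(K,H)\to H^1(K,S)$ is surjective. We claim that $\phi_K$ kills its kernel.

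Suppose first that $\alpha\in H^1(K,H)$ dies in $H^1(K,\Htor)$. Let $E/K$ be a finite extension splitting $H$. Since $K$ has cohomological dimension $2$, the corestriction $H^2(E,\mu)\to H^2(K,\mu)$ is surjective. So \eqref{seqmu} shows that $\alpha=\cores_{E/K}\alpha'$ for some $\alpha'\in H^1(E,H)$. By Lemma \ref{elliptic}, $\alpha'$ comes from $H^1(E,T)$ for a maximal torus $T\subset H_E$ split by an unramified extension. The units of an unramified extension are cohomologically trivial, and remain so after tensoring with $T_*$. Hence every element of $H^1(E,T)$ has the form $\lambda\cup\pi_E$, with $\lambda\in H^1(E,T_*)$ and $\pi_E$ a uniformizer. Thus $\alpha'$ is a Kummer class, and $\phi_K(\alpha)=N_{E/K}\phi_E(\alpha')=0$.

Now let $\alpha$ be any element of $\ker\psi$. Its image in $H^1(K,\Htor)$ is the boundary of some $(u_i)\in P(K)=\prod_iL_i^\times$. Let $j_i$ be the canonical cocharacter of the $i$th factor of $P$, defined over $L_i$, and let $\lambda_i\in H^1(L_i,\Htor_*)$ be its boundary. Then $(u_i)$ is the product of the norms of the points $j_i(u_i)\in P(L_i)$. So the image of $\alpha$ is $\sum_i\cores_{L_i/K}(\lambda_i\cup u_i)$, a sum of corestrictions of Kummer classes. By Lemma \ref{alcove} and Proposition \ref{mackey}, it is also the image of a class $\alpha_1$ with $\phi_K(\alpha_1)=0$. The previous paragraph applies to $\alpha-\alpha_1$, and the claim follows.

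We thus obtain a surjection
\[\overline\phi:H^1(K,S)\to A_0(X).\]
The $H$-torsor $G\to Y$ induces an $S$-torsor on $Y$. Since $S$ is flasque, this extends to an $S$-torsor $\mathcal T$ on $X$ (\cite[\S2]{CS}). Each $\gamma\in H^1(K,\widehat S)$ gives a class $\mathcal T\cup\gamma\in\Br(X)$, and by construction
\[\langle\overline\phi(\beta),\mathcal T\cup\gamma\rangle=\operatorname{inv}_K(\beta\cup\gamma)\qquad\text{for all }\beta\in H^1(K,S).\]
The right-hand side is a perfect pairing of finite groups, by Tate--Nakayama duality. Hence $\overline\phi$ is an isomorphism and \eqref{BM} has trivial left kernel.

Finally, $H^1(K,\widehat P)$ and $\Sha^2_\omega(K,\widehat P)$ vanish because $\widehat P$ is a permutation module, and $\widehat S$ has trivial $H^1$ on procyclic subgroups because it is flasque. The sequence $0\to\widehat P\to\widehat S\to\widehat H\to0$ therefore gives $H^1(K,\widehat S)\simeq\Sha^1_\omega(K,\widehat H)$. By \eqref{brauer}, the two groups in \eqref{BM} have the same order, so the pairing is perfect.

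If $z$ is a zero-cycle of degree one, then $z-[o]$ lies in the image of $\phi_K$. So $z$ is rationally equivalent to a point of $Y(K)$.
\end{proof}

\section{An application over number fields}

\begin{proof}[Proof of Corollary \ref{global}]
The reductions of \S\ref{reductions} are valid over $k$, so we may assume that $G$ is quasi-trivial and $H$ is reductive. By \eqref{brauer}, we have $\Br(X_{k_v})=\Br(k_v)$ whenever the decomposition group at $v$ acts on $\widehat H$ through a cyclic group. This covers the archimedean places and all finite places outside a finite set $\Omega$. By Theorem \ref{main}, $A_0(X_{k_v})=0$ for every finite place $v\notin\Omega$.

For $v\in\Omega$, use Theorem \ref{main} to choose $y_v\in Y(k_v)$ rationally equivalent to $z$. At the other places put $y_v=o$. At every place, each element of $\Br(X)$ takes the same value on $y_v$ as on $z$. Since $z$ is a global cycle, the adelic point $(y_v)$ is orthogonal to $\Br(X)$. By Borovoi's theorem (\cite{Bor96}), the Brauer--Manin obstruction is the only obstruction to weak approximation on $X$. So there is a point $y\in Y(k)$ as close as we wish to $y_v$ for all $v\in\Omega$. The groups $\Br(X_{k_v})/\Br(k_v)$ are finite and evaluation is locally constant, so we may assume that $[y]-[y_v]$ is orthogonal to $\Br(X_{k_v})$ for $v\in\Omega$. By Theorem \ref{main}, $y$ is then rationally equivalent to $z$ over $k_v$ for $v\in\Omega$. At the remaining finite places this holds because $A_0(X_{k_v})=0$.
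\end{proof}

\begin{thebibliography}{BDH13}

\bibitem[Bor96]{Bor96} M.~Borovoi, \emph{The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J. reine angew. Math. \textbf{473} (1996), 181--194.

\bibitem[Bor98]{Bor98} M.~Borovoi, \emph{Abelian Galois cohomology of reductive groups}, Mem. Amer. Math. Soc. \textbf{132} (1998), no.~626.

\bibitem[BDH13]{BDH} M.~Borovoi, C.~Demarche, and D.~Harari, \emph{Complexes de groupes de type multiplicatif et groupe de Brauer non ramifi\'e des espaces homog\`enes}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 651--692.

\bibitem[BK04]{BK} M.~Borovoi and B.~Kunyavski\u{\i}, \emph{Arithmetical birational invariants of linear algebraic groups over two-dimensional geometric fields}, with an appendix by P.~Gille, J. Algebra \textbf{276} (2004), 292--339.

\bibitem[CT83]{CT83} J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

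\bibitem[CT95]{CT95} J.-L. Colliot-Th\'el\`ene, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux \textbf{7} (1995), 51--73.

\bibitem[CT05]{CT05} J.-L. Colliot-Th\'el\`ene, \emph{Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math. \textbf{159} (2005), 589--606.

\bibitem[CT08]{CT08} J.-L. Colliot-Th\'el\`ene, \emph{R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. \textbf{618} (2008), 77--133.

\bibitem[CT11]{CT11} J.-L. Colliot-Th\'el\`ene, \emph{Groupe de Chow des z\'ero-cycles sur les vari\'et\'es $p$-adiques (d'apr\`es S.~Saito, K.~Sato et al.)}, S\'eminaire Bourbaki, Ast\'erisque \textbf{339} (2011).

\bibitem[CK06]{CK} J.-L. Colliot-Th\'el\`ene and B.~Kunyavski\u{\i}, \emph{Groupe de Picard et groupe de Brauer des compactifications lisses d'espaces homog\`enes}, J. Algebraic Geom. \textbf{15} (2006), 733--752.

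\bibitem[CS87]{CS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications}, J. Algebra \textbf{106} (1987), 148--205.

\bibitem[FP15]{FP} R.~Fedorov and I.~Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 169--193.

\bibitem[Gil01]{Gil01} P.~Gille, \emph{Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\leq2$}, Compositio Math. \textbf{125} (2001), 283--325.

\bibitem[Gil04]{Gil04} P.~Gille, \emph{Type des tores maximaux des groupes semi-simples}, J. Ramanujan Math. Soc. \textbf{19} (2004), 213--230.

\bibitem[Gil19]{Gil19} P.~Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\leq2$}, Lecture Notes in Math. \textbf{2238}, Springer, 2019.

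\bibitem[HS05]{HS} D.~Harari and T.~Szamuely, \emph{Arithmetic duality theorems for $1$-motives}, J. reine angew. Math. \textbf{578} (2005), 93--128.

\bibitem[ILA23]{ILA} D.~Izquierdo and G.~Lucchini Arteche, \emph{Transfer principles for Galois cohomology and Serre's conjecture II}, arXiv:2308.00903.

\bibitem[KS03]{KS} J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. \textbf{120} (2003), 251--267.

\bibitem[Kot86]{Kot} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Lic69]{Lic} S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969), 120--136.

\bibitem[Mer08]{Mer} A.~Merkurjev, \emph{$R$-equivalence on three-dimensional tori and zero-cycles}, Algebra Number Theory \textbf{2} (2008), 69--89.

\bibitem[PS95]{PS} R.~Parimala and V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. \textbf{122} (1995), 83--117.

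\bibitem[Rag04]{Rag} M.~S. Raghunathan, \emph{Tori in quasi-split groups}, J. Ramanujan Math. Soc. \textbf{19} (2004), 281--287.

\bibitem[SS10]{SS} S.~Saito and K.~Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. (2) \textbf{172} (2010), 1593--1639.

\bibitem[Ser94]{Ser} J.-P. Serre, \emph{Cohomologie galoisienne}, 5th ed., Lecture Notes in Math. \textbf{5}, Springer, 1994.

\end{thebibliography}

\end{document}
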